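# Topological Hochschild homology of Johnson–Wilson spectra at all heights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the homotopy groups and the homotopy type of $\mathrm{THH}(E(n))$ for every height $n$ and every prime $p$. The homotopy groups form the subalgebra of the rational de Rham algebra generated by $E(n)_*$ and the differentials of the coefficients of the logarithm. The spectrum is a wedge of $n+1$ indecomposable $E(n)$-modules. Ausoni and Richter conjectured a splitting into $2^n$ chromatic localizations of $E(n)$. We prove that these are the layers of a filtration, and that the splitting fails for every $n\ge2$. This corrects their theorem at height two, where we compute the nonzero attaching map. The formula for the homotopy groups also holds for Lubin–Tate theories of all heights.

## 1. Introduction

Write $L_i$ for Bousfield localization at $E(i)$.

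### Previous results

McClure and Staffeldt [MS] obtained the splitting $\mathrm{THH}(E(1))\simeq E(1)\vee\Sigma^{2p-1}L_0E(1)$. Stonek [St] determined $\mathrm{THH}(KU)$ multiplicatively.

Ausoni and Richter [AR] computed $K(i)_*\mathrm{THH}(E(n))$ for odd $p$, assuming that $E(n)$ is an $\mathbb E_3$-ring. Under the same assumption, their Theorem 5.4 asserts that the cofibre of $E(2)\to\mathrm{THH}(E(2))$ is
$$\Sigma^{2p-1}L_1E(2)\vee\Sigma^{2p^2-1}L_0E(2)\vee\Sigma^{2p^2+2p-2}L_0E(2).\tag{1}$$
Their Conjecture 5.7 is that, for sufficiently commutative $E(n)$,
$$\mathrm{THH}(E(n))\simeq\bigvee_{U\subseteq\{1,\dots,n\}}\Sigma^{e(U)}L_{n-\max U}E(n),\qquad e(U)=\sum_{j\in U}(2p^j-1),\tag{2}$$
where $\max\emptyset=0$.

Hahn and Wilson [HW2] have since constructed $\mathbb E_3$-forms of $BP\langle n\rangle$. Their THH with coefficients in various quotients is computed in [ACH, AC]. Agarwal [Ag] described THH of the height two Lubin–Tate theory by cofibre sequences and conjectured that these do not split. I know of no previous computation of $\mathrm{THH}(E(n))$ for $n\geq3$, and of no previous correction of (1).

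### A general formula

Let $A$ be an evenly graded commutative $MU_*$-algebra. For each prime $p$ put
$$v_0=p,\qquad I_h=(v_0,\dots,v_{h-1}),\qquad R_h=A/I_hA,\qquad S_h=v_h^{-1}R_h,$$
with $I_0=0$. Call $A$ *chromatically regular* if it is Noetherian and Landweber exact, and if $A_{\mathbb Q}=A\otimes\mathbb Q$ and the rings $S_h$, for all $p$ and all $h\ge1$, are regular or zero.

Let $\log(x)=\sum m_ix^{i+1}\in A_{\mathbb Q}[[x]]$ be the logarithm of the formal group law of $A$. Define
$$D^*=\bigoplus_kD^k\ \subseteq\ \Omega^*_{A_{\mathbb Q}/\mathbb Q}$$
to be the subring generated by $A$, the forms $da$ for $a\in A$, and the forms $dm_i$. The $k$-form $a_0\,da_1\cdots da_k$ has topological degree $k+\sum|a_i|$.

We consider ring spectra $E$ with $A=\pi_*E$ even and commutative, of either of two types:

* **(a)** $E$ is an $\mathbb E_2$-ring with a complex orientation.
* **(b)** $E$ is an $\mathbb E_1$-$MU$-algebra, and $A$ is a localization of a quotient of $MU_*$.

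**Theorem A.** *Let $E$ be of type (a) or (b), with $A$ chromatically regular.*

1. *$D^1$ is a flat $A$-module, and $D^k=\Lambda_A^kD^1$.*
2. *$\pi_*\mathrm{THH}(E)\cong D^*$, as $A$-algebras in type (a) and as $MU_*$-modules in type (b). In particular, these groups are torsion-free.*
3. *$\mathrm{THH}(E)\simeq\bigvee_{k\ge0}T_k$, where $T_k$ represents $E_*(-)\otimes_AD^k$ and the inclusion of $T_0=E$ is the canonical map.*
4. *If $A$ is countable, $T_k$ underlies a left $E$-module with homotopy $D^k$, and such a module is unique up to equivalence. In type (a), the splitting is then one of $E$-modules.*

This applies to $KU$. It also applies to every Lubin–Tate theory, since the rings $A_{\mathbb Q}$ and $S_h$ attached to $W(\kappa)[[u_1,\dots,u_{n-1}]][u^{\pm1}]$ are regular or zero.

### Johnson–Wilson spectra

Fix any prime $p$ and any $n\ge1$. Let $\ell_j=m_{p^j-1}$. The Hazewinkel generators are defined by
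$$p\ell_m=\sum_{i=0}^{m-1}\ell_i\,v_{m-i}^{p^i}.\tag{3}$$

A *form of $E(n)$* is a ring spectrum of type (a) or (b) with
$$A=\mathbb Z_{(p)}[v_1,\dots,v_n][w^{-1}],$$
where $w$ is a homogeneous polynomial congruent to $v_n$ modulo $I_n$. Such an $A$ is countable and chromatically regular. The form is *standard* if $w=v_n$ and $v_m=0$ in $A$ for $m>n$.

Standard forms of type (b) exist for all $n$ and $p$, because quotients of $MU_{(p)}$ by regular sequences admit $\mathbb E_1$-$MU$-algebra structures [An, HW1]. Forms of type (a) also exist for all $n$ and $p$: invert $v_n$ in the $\mathbb E_3$-forms of [HW2]. So the next theorem needs no unproved commutativity hypothesis.

Put $\lambda_j=d\ell_j$, of degree $2p^j-1$. Differentiating (3) gives
$$dv_m=p\lambda_m-\sum_{i=1}^{m-1}\Big(v_{m-i}^{p^i}\,\lambda_i+p^i\ell_i\,v_{m-i}^{p^i-1}\,dv_{m-i}\Big).\tag{4}$$
Since $p^i\ell_i\in BP_*$, this recursively expresses $dv_m$ as a $BP_*$-linear combination of $\lambda_1,\dots,\lambda_m$.

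**Theorem B.** *Let $E$ be a form of $E(n)$.*

1. *$\mathrm{THH}(E)\simeq T_0\vee\dots\vee T_n$, as spectra, and as $E$-modules in type (a). For a standard form,*
$$\pi_*\mathrm{THH}(E(n))\cong\Lambda_{E(n)_*}(\lambda_1,\lambda_2,\dots)\big/(dv_{n+1},dv_{n+2},\dots).$$
2. *The $E$-modules $T_0,\dots,T_n$ are indecomposable. Every $E$-module retract of their wedge is equivalent to the wedge of a subset of them.*
3. *Each $T_k$ has a filtration $0=F_{-1}\to F_0\to\dots\to F_n=T_k$ by $E$-modules with*
$$F_j/F_{j-1}\simeq\bigvee_{|U|=k,\ \max U=j}\Sigma^{e(U)}L_{n-j}E.$$
*Thus the $2^n$ spectra in (2) are the layers of a filtration of $\mathrm{THH}(E)$.*
4. *For $0<i<n$, no suspension of $L_iE$ is a retract of the spectrum $\mathrm{THH}(E)$. Hence (2) fails for all $n\ge2$ and all $p$, and so does (1).*

At height two there is one attaching map. Let $\hat A$ be the degreewise $p$-completion of $A[v_1^{-1}]$, so that $\hat A=\pi_*L_{K(1)}E$ [Ho].

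**Theorem C.** *Let $E$ be a standard form of $E(2)$. Then*
$$\mathrm{THH}(E)\simeq E\vee T_1\vee\Sigma^{2p^2+2p-2}L_0E,$$
*where $T_1$ is the fibre of the nonzero composite*
$$\Sigma^{2p^2-1}L_0E\xrightarrow{\ \theta\ }\Sigma^{2p-1}L_0L_{K(1)}E\xrightarrow{\ \partial\ }\Sigma^{2p}L_1E.$$
*Here $\partial$ is the boundary map of the chromatic fracture square. Writing $p^{m-2}\lambda_m=a_m\lambda_1+b_m\lambda_2$, we have*
$$\theta=-\lim_{m\to\infty}\frac{a_m}{b_m}\in\hat A,\qquad \theta\equiv\frac{v_1^{p+1}v_2^{p-1}-v_2^p}{v_1^{p^2}}\pmod p .$$

This locates the error in the proof of [AR, Theorem 5.4]. That proof shows that the attaching map becomes null in $\Sigma^{2p}L_0E$ and in $\Sigma^{2p}L_{K(1)}E$, and concludes that it is null. It follows only that it factors through $\partial$. The computations of Morava $K$-theory in [AR] are not affected.

**Sources of ideas.** The étaleness argument in Proposition 2.3 generalizes [AR, Proposition 3.3], whose proof is credited there to Goerss. The filtration extends the construction of [AR, Lemma 5.3]. The identity $\sigma\ell_j=\lambda_j$ and formula (4) for $\mathrm{THH}(BP)$ are due to Rognes [Ro]. The main new steps are integral flatness (Proposition 2.3) and a separatedness statement (Lemma 4.2).

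## 2. The algebra of cooperations

Let $E$ be of type (a) or (b), with $A$ Landweber exact and formal group law $G$. Then $A$ is torsion-free, and $E_*X=A\otimes_{MU_*}MU_*X$ by Landweber's theorem [La]. Thus
$$\Gamma:=\pi_*(E\wedge E)=A\otimes_{MU_*}MU_*MU\otimes_{MU_*}A.$$
The functor $A\otimes_{MU_*}-$ is exact on comodules, in particular on extended comodules. So $\Gamma$ is flat over $A$ through either unit $\eta_L,\eta_R$, and there is a Künneth isomorphism
$$\pi_*(E\wedge E\wedge X)\cong\Gamma\otimes_AE_*X.\tag{5}$$
Let $J$ be the kernel of the multiplication $\Gamma\to A$.

The skeleton filtration of the cyclic bar construction gives a strongly convergent spectral sequence
$$E^2_{s,*}=H_s(C_\bullet)\Longrightarrow\pi_*\mathrm{THH}(E),\qquad C_s=\pi_*E^{\wedge(s+1)}.\tag{6}$$

**Lemma 2.1.** *$C_\bullet$ is a simplicial commutative ring, and $H_*(C_\bullet)\cong\mathrm{Tor}^\Gamma_*(A,A)$ as rings.*

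*Proof.* By (5), each $C_s$ is even and flat over $A$, hence torsion-free. So it is a subring of $C_s\otimes\mathbb Q=A_{\mathbb Q}^{\otimes(s+1)}$. The simplicial operators are restrictions of those in the Hochschild complex of the commutative ring $A_{\mathbb Q}$. They are therefore ring maps.

Likewise, the two-sided bar construction gives a simplicial commutative ring $B_s=\pi_*E^{\wedge(s+2)}$. It is a $\Gamma$-algebra through the two outer factors, and the extra degeneracy shows that it resolves $A$. By (5), $B_s\cong\Gamma\otimes_AC_s$. So $B_s$ is flat over $\Gamma$, and $A\otimes_\Gamma B_s\cong C_s$. These last isomorphisms respect the simplicial operators, since they do so rationally. ∎

In the commutative algebra that follows, we forget gradings when convenient.

**Lemma 2.2.** *Let $A$ be Noetherian, and let $M$ be a complex of $A$-modules in nonnegative homological degrees. Suppose that $M\otimes^{\mathbf L}_A\kappa(\mathfrak p)$ has homology only in degree $0$ for every prime ideal $\mathfrak p$. Then $M\simeq H_0M$, and this module is flat.*

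*Proof.* Call a finitely generated module $N$ *good* if $H_i(M\otimes^{\mathbf L}N)=0$ for all $i>0$. Extensions of good modules are good.

Suppose some $A/\mathfrak p$ is not good, and choose the prime $\mathfrak p$ maximal with this property. For $x\notin\mathfrak p$, the module $A/(\mathfrak p,x)$ has a finite filtration with quotients $A/\mathfrak q$ for primes $\mathfrak q\supsetneq\mathfrak p$. So it is good. Hence $x$ acts bijectively on $H_i(M\otimes^{\mathbf L}A/\mathfrak p)$ for $i>0$. That group therefore equals $H_i(M\otimes^{\mathbf L}\kappa(\mathfrak p))=0$, a contradiction.

So every finitely generated module is good. The case $N=A$ gives $M\simeq H_0M$, and the general case gives flatness. ∎

We use three standard results. The symbol $\mathbb L$ denotes the algebraic cotangent complex.

* **Lazard** [Lu, Lecture 14, Theorem 1]. Given two formal group laws of height exactly $h$ over an $\mathbb F_p$-algebra $R$, with $1\le h<\infty$, the algebra classifying isomorphisms between them is a filtered colimit of finite étale $R$-algebras.
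* **Popescu** [SP, Tag 07GC]. A regular Noetherian algebra over a prime field is a filtered colimit of smooth algebras. Its cotangent complex over that field is therefore a flat module in degree $0$.
* **Quillen** [Qu, §6]. If $A=\Gamma/J$ and $\mathbb L_{A/\Gamma}\simeq(J/J^2)[1]$ with $J/J^2$ flat over $A$, then the natural ring map $\Lambda^*_A(J/J^2)\to\mathrm{Tor}_*^\Gamma(A,A)$ is an isomorphism.

**Proposition 2.3.** *If $A$ is chromatically regular, then $J/J^2$ is flat over $A$ and*
$$\mathrm{Tor}_*^\Gamma(A,A)\cong\Lambda_A^*(J/J^2)\cong D^*.$$

*Proof.* Regard $\Gamma$ as an $A$-algebra through $\eta_L$, and put $M=A\otimes^{\mathbf L}_\Gamma\mathbb L_{\Gamma/A}$. The transitivity triangle for $A\to\Gamma\to A$ gives $\mathbb L_{A/\Gamma}\simeq M[1]$ and $H_0M=J/J^2$.

Let $x:A\to\kappa$ be a residue field, and put $\Gamma_\kappa=\kappa\otimes_A\Gamma$. Since $\Gamma$ is flat over $A$,
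$$\kappa\otimes_A^{\mathbf L}M\simeq\kappa\otimes^{\mathbf L}_{\Gamma_\kappa}\mathbb L_{\Gamma_\kappa/\kappa}.\tag{7}$$
We claim that this has homology only in degree $0$.

If $\kappa$ has characteristic $0$, then $\Gamma_\kappa=\kappa\otimes_{\mathbb Q}A_{\mathbb Q}$, and Popescu's theorem proves the claim.

Suppose $\kappa$ has characteristic $p$. The ideals $I_jA$ stabilize. So for large $j$, multiplication by $v_j$ on $R_j$ is both zero and injective, and $R_j=0$. Therefore $x_*G$ has some finite height $h$.

A $\kappa$-algebra map $\Gamma_\kappa\to B$ is a pair consisting of a ring map $y:A\to B$ and a strict isomorphism $f:y_*G\to x_*G$. For $u\in B^\times$, define $y_u(a)=u^jy(a)$ for $a$ of degree $2j$. Then $t\mapsto ut$ is an isomorphism $(y_u)_*G\to y_*G$. The assignment
$$(y,f,u)\longmapsto\big(y_u,\ t\mapsto f(ut)\big)$$
shows that $\Gamma_\kappa[u^{\pm1}]$ classifies pairs $(y,f)$ in which $f$ is an arbitrary isomorphism.

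In any such pair, $y$ factors through $S_h$. So $\Gamma_\kappa[u^{\pm1}]$ is the algebra of isomorphisms between two formal group laws of height exactly $h$ over $\kappa\otimes_{\mathbb F_p}S_h$. By Lazard's and Popescu's theorems, its cotangent complex over $\kappa$ is a flat module in degree $0$. Take its fibre at the point given by the augmentation and $u=1$. This fibre is the direct sum of (7) and $\kappa\,du$, which proves the claim.

Lemma 2.2 and Quillen's theorem now give flatness and the first isomorphism.

Exterior powers of flat modules are flat, hence torsion-free. So $\Lambda^*_A(J/J^2)$ embeds in its rationalization. Since $\Gamma\otimes\mathbb Q=A_{\mathbb Q}\otimes A_{\mathbb Q}$, that rationalization is $\Omega^*_{A_{\mathbb Q}/\mathbb Q}$, with $[\eta_Ra-\eta_La]=da$.

It remains to identify the image of $J/J^2$. Let $b(t)=t+\sum_{i\ge1}b_it^{i+1}$ be the universal strict isomorphism, so that $\eta_R\log=(\eta_L\log)\circ b$. The ideal $J$ is generated by the $b_i$ and the elements $\eta_Ra-\eta_La$. Working rationally modulo $J^2$ gives
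$$\sum_{i\ge1}dm_i\,t^{i+1}=\log'(t)\sum_{i\ge1}[b_i]\,t^{i+1}.$$
The series $\log'(t)$ lies in $1+tA[[t]]$. So the $[b_i]$ and the $dm_i$ span the same $A$-module, and the image is $D^1$. ∎

## 3. Proof of Theorem A

Part 1 is contained in Proposition 2.3.

Let $\sigma:\pi_*E\to\pi_{*+1}\mathrm{THH}(E)$ be the natural suspension map of [MS, §3]. The class $\sigma a$ has skeleton filtration at most $1$. It is represented in (6) by $1\otimes a$, that is, by $da$.

### Part 2 in type (a)

The cyclic bar construction is a simplicial $\mathbb E_1$-ring. So (6) is multiplicative, with the shuffle product on $E^1$. By Proposition 2.3, $E^2$ is generated by columns $0$ and $1$. The spectral sequence therefore collapses, and $\pi_*\mathrm{THH}(E)$ is torsion-free.

Filtration $0$ is $A$, which is even, while column $1$ lies in odd total degrees. Hence filtration $1$ is $A\oplus P$, where $P$ is its odd part, and $P\cong D^1$.

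For $a\in A$ and $\xi\in P$, the commutator $a\xi-\xi a$ is odd and has filtration $0$. So it vanishes.

We next show that elements of $P$ anticommute. By torsion-freeness it suffices to prove
$$\sigma a\,\sigma b+\sigma b\,\sigma a=0\quad\text{in }\pi_*\mathrm{THH}(E_{\mathbb Q})$$
for homogeneous $a,b\in A_{\mathbb Q}$.

Let $Y$ be the free $\mathbb E_2$-$H\mathbb Q$-algebra on classes $x,y$ of degrees $|a|,|b|$. Map it to $E_{\mathbb Q}$ by $x\mapsto a$ and $y\mapsto b$. Both $Y$ and its cyclic bar construction are graded by the weights in $x$ and $y$. Put $q=|a|+|b|$. The space of binary $\mathbb E_2$-operations is a circle. So the weight $(1,1)$ part of $\pi_*Y$ has a basis consisting of $xy$ in degree $q$ and a class $z$ in degree $q+1$.

The class $c=\sigma x\,\sigma y+\sigma y\,\sigma x$ has weight $(1,1)$ and degree $q+2$. It has filtration at most $1$, because the two shuffle products cancel. In this weight and total degree, columns $0$ and $1$ of the normalized $E^1$-term are spanned by $1\otimes z$. Hence $c$ is a multiple of $\sigma z$. Since $z$ has odd degree, it maps to zero in $A_{\mathbb Q}$. So $c$ maps to zero, as required.

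By torsion-freeness again, elements of $P$ square to zero. We obtain an $A$-algebra map $\Lambda_A^*P\to\pi_*\mathrm{THH}(E)$. It is an isomorphism on associated graded groups, hence an isomorphism.

### Part 2 in type (b)

For $MU$ we have $MU_*MU=MU_*[b_1,b_2,\dots]$. By Lemma 2.1, the $E^2$-term for $MU$ is the exterior algebra on the free module $P_{MU}$ with basis $[b_i]$. The preceding argument applies to it. It gives collapse and the known isomorphism $\pi_*\mathrm{THH}(MU)=\Lambda^*_{MU_*}P_{MU}$.

Write $A=W^{-1}(MU_*/I)$, where $I=\ker(MU_*\to A)$ and $W$ is a multiplicative set of homogeneous elements. The ring $\Gamma$ is obtained from $A[b_1,b_2,\dots]$ by killing $\eta_R(I)$ and inverting $\eta_R(W)$. Hence $J/J^2$ is the quotient of $A\otimes_{MU_*}P_{MU}$ by the classes $\sigma x$ with $x\in I$. It follows that
$$D^*\cong W^{-1}\pi_*\mathrm{THH}(MU)\big/(x,\ \sigma x: x\in I).\tag{8}$$

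The cyclic bar construction of $E$ is a module over that of $MU$, and $MU\to E$ induces a map of modules. The set $W$ acts invertibly on (6) and on its abutment. By (8), the map $W^{-1}E^2(MU)\to E^2(E)$ is onto. So (6) collapses.

The map
$$W^{-1}\pi_*\mathrm{THH}(MU)\longrightarrow\pi_*\mathrm{THH}(E)$$
is linear over its source. By naturality it kills $x$ and $\sigma x$ for $x\in I$, so it factors through $D^*$. The resulting map sends $D^k$ into filtration $k$ and induces the isomorphism $D^k\cong E^\infty_{k,*}$. It is therefore an isomorphism.

### Part 3

Since $D^k$ is flat over $A$, the functor
$$X\longmapsto E_*X\otimes_AD^k=MU_*X\otimes_{MU_*}D^k$$
is a homology theory. In both types, $\mathrm{THH}(E)$ is an $MU$-module in the homotopy category. So the inclusion $D^k\subseteq\pi_*\mathrm{THH}(E)$ gives a natural transformation from this theory to $\mathrm{THH}(E)_*X$.

By Adams's representability theorem [Ad], the theory is represented by a spectrum $T_k$, and the transformation by a map $T_k\to\mathrm{THH}(E)$. For $k=0$ we take the canonical map from $E$. The wedge of these maps is an isomorphism on homotopy groups.

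### Part 4

If $A$ is countable, $D^k$ is a countably presented flat module. It therefore has projective dimension at most one [Je]. Adding free summands gives a graded free resolution of length one.

Realize this resolution by a map of free $E$-modules. Its cofibre has homotopy $D^k$, and by flatness it represents $E_*(-)\otimes_AD^k$. So we may take this cofibre as $T_k$. For any $E$-module $X$, the cofibre sequence shows that every $A$-linear map $D^k\to\pi_*X$ is induced by an $E$-module map $T_k\to X$. This gives both uniqueness and the $E$-linear splitting. ∎

## 4. The summands for $E(n)$

From now on $E$ is a form of $E(n)$. For $0\le h\le n$, the ring $R_h$ is a Noetherian domain. For $h<n$, the element $v_h$ is prime in $R_h$. Also $S_n=R_n$.

### A presentation

Write $A=BP_*[w^{-1}]/(v_m-f_m:m>n)$, with $f_m\in\mathbb Z_{(p)}[v_1,\dots,v_n][w^{-1}]$. The law $G$ is strictly isomorphic to its $p$-typification, so
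$$\Gamma\cong A\otimes_{BP_*}BP_*[t_1,t_2,\dots]\otimes_{BP_*}A.$$
The formula $\eta_R\ell_j=\sum_{i=0}^j\ell_it_{j-i}^{p^i}$ [Ra2, A2.1.27] gives $[t_j]=d\ell_j=\lambda_j$ in $J/J^2$. Linearizing the relations of $\Gamma$ gives
$$D^1=A\{\lambda_1,\lambda_2,\dots\}\big/(dv_m-df_m:m>n).\tag{9}$$
Here $dv_m$ is the element of the free module defined by (4), and $df_m$ is an $A$-linear combination of $dv_1,\dots,dv_n$.

We have $D^k=0$ for $k>n$, because $\Omega^1_{A_{\mathbb Q}/\mathbb Q}$ is free of rank $n$. Theorem B(1) now follows from (9) and Theorem A.

**Lemma 4.1.** *For $0\le h\le n$, the $S_h$-module $S_h\otimes_AD^1$ is free on $\lambda_1,\dots,\lambda_{n-h}$.*

*Proof.* Work in the free module $S_h\{\lambda_1,\lambda_2,\dots\}$. If $h=0$, formula (4) gives $dv_j\equiv p\lambda_j$ modulo $\lambda_1,\dots,\lambda_{j-1}$. If $h\ge1$, it gives $dv_1=\dots=dv_h=0$ and, by induction on $j\geq 1$,
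$$dv_{h+j}\equiv-v_h^{p^j}\lambda_j\pmod{\lambda_1,\dots,\lambda_{j-1}}.$$
In both cases, for every $j$, the lists $dv_{h+1},\dots,dv_{h+j}$ and $\lambda_1,\dots,\lambda_j$ are bases of the same submodule.

The relations (9) express the basis elements $dv_m$ with $m>n$ in terms of $dv_{h+1},\dots,dv_n$. So the quotient is free on $dv_{h+1},\dots,dv_n$, hence on $\lambda_1,\dots,\lambda_{n-h}$. ∎

Combining this with flatness, we get for $0\le h\le n$:
$$D^k/I_hD^k\text{ is a torsion-free }R_h\text{-module of rank }\binom{n-h}{k}.\tag{10}$$
In particular, $D^1=I_nD^1$.

### Separatedness

**Lemma 4.2.** *If $h,k\ge0$ and $h+k<n$, then $\bigcap_{m}v_h^m\,(D^k/I_hD^k)=0$.*

*Proof.* Put $R=R_h$, $v=v_h$, $r=n-h$ and $N=D^1/I_hD^1$. Then $D^k/I_hD^k=\Lambda^k_RN$. Let $\mathcal O=R_{(v)}$, a discrete valuation ring with fraction field $K$. Let $\hat{\mathcal O}$ and $\hat K$ be the completions. The vector space $V=N\otimes_RK$ has dimension $r$.

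The $\mathcal O$-module $N\otimes_R\mathcal O$ is torsion-free. By Lemma 4.1 at height $h+1$, its reduction modulo $v$ has basis $\lambda_1,\dots,\lambda_{r-1}$. So its $v$-adic completion is free over $\hat{\mathcal O}$ on these elements. The completion map extends to a surjective $\hat K$-linear map
$$\rho:V\otimes_K\hat K\longrightarrow\hat K^{r-1},\qquad\rho(N)\subseteq\hat{\mathcal O}^{r-1}.$$
Let $\zeta$ span its one-dimensional kernel.

*Claim: if $V'\subseteq V$ is a $K$-subspace with $\zeta\in V'\otimes_K\hat K$, then $V'=V$.*

It suffices to show that a $K$-linear form $\phi:V\to K$ with $\phi(\zeta)=0$ is zero. Over $\hat K$, such a form factors through $\rho$. So for some $c\ge0$,
$$\phi(N)\subseteq K\cap v^{-c}\hat{\mathcal O}=v^{-c}\mathcal O.$$
By Lemma 4.1, $N[v^{-1}]$ is finitely generated over $R[v^{-1}]$. So $g\phi(N)\subseteq R[v^{-1}]$ for some nonzero $g\in R$. Therefore
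$$\mathfrak a:=gv^c\phi(N)\subseteq\mathcal O\cap R[v^{-1}]=R.$$
Thus $\mathfrak a$ is an ideal of $R$, and $\mathfrak a=I_n\mathfrak a$ because $N=I_nN$. Since $R$ is a Noetherian domain and $I_nR\ne R$, Nakayama's lemma gives $\mathfrak a=0$. So $\phi=0$, which proves the claim.

Now let $\omega\in\Lambda^k_RN\subseteq\Lambda^k_KV$ be divisible by every power of $v$. Its image in the finite free module $\Lambda^k(\hat{\mathcal O}^{r-1})$ is zero. So $\omega$ lies in the ideal generated by $\zeta$ in the exterior algebra of $V\otimes_K\hat K$, and $\zeta\wedge\omega=0$.

Apply the claim to $V'=\{\xi\in V:\xi\wedge\omega=0\}$. It shows that $\xi\wedge\omega=0$ for all $\xi\in V$. Since $k<\dim V$, this forces $\omega=0$. ∎

**Lemma 4.3.** *Let $0\le k\le n$. If $M$ is an $A$-module with $M=I_{n-k}M$, then $\mathrm{Hom}_A(M,D^k)=0$.*

*Proof.* We show that $\mathrm{Hom}_A(M,D^k/I_hD^k)=0$ by downward induction on $h\le n-k$. The case $h=n-k$ is clear. For $h<n-k$, flatness gives an exact sequence
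$$0\to D^k/I_hD^k\xrightarrow{\,v_h\,}D^k/I_hD^k\to D^k/I_{h+1}D^k\to0.$$
By induction, $v_h$ acts surjectively on $\mathrm{Hom}_A(M,D^k/I_hD^k)$. So every homomorphism has image in $\bigcap_mv_h^m(D^k/I_hD^k)$, which is zero by Lemma 4.2. ∎

### Proof of Theorem B(2)

Suppose $D^k=M\oplus M'$. By (10), $D^k/I_{n-k}D^k$ is torsion-free of rank one over a domain. So one summand, say $M$, satisfies $M=I_{n-k}M$. Lemma 4.3 applied to the inclusion gives $M=0$. Hence $D^k$ is indecomposable, and so is $T_k$.

For $j>k$, (10) gives $D^j=I_{n-k}D^j$. So $\mathrm{Hom}_A(D^j,D^k)=0$, and endomorphisms of $D^0\oplus\dots\oplus D^n$ are triangular matrices.

Let $\epsilon$ be an idempotent endomorphism preserving topological degree, and let $\epsilon_0$ be its diagonal part. By indecomposability, each diagonal entry is $0$ or $1$. The endomorphism
$$u=\epsilon\epsilon_0+(1-\epsilon)(1-\epsilon_0)$$
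is triangular with identity diagonal, hence invertible. It satisfies $\epsilon u=u\epsilon_0$. So the image of $\epsilon$ is isomorphic to the sum of a subset of the $D^k$.

This determines the homotopy module of any retract. By the proof of Theorem A(4), the retract is equivalent to the corresponding wedge of the $T_k$. ∎

## 5. The filtration and its failure to split

We use the following standard facts. The functor $L_i$ is smashing [Ra3, Theorem 7.5.6], and it is localization at $K(0)\vee\dots\vee K(i)$ [Ra1]. Consequently, an $L_i$-local, $K(i)$-acyclic spectrum is $L_{i-1}$-local, where $L_{-1}=0$.

For $i\geq1$, the map $BP_*\to\pi_*L_iBP$ is injective with cokernel $\Sigma^{-i}BP_*/(p^\infty,\dots,v_i^\infty)$ [Ra1, §6]. Since $L_i$ is smashing, Landweber exactness gives an exact sequence
$$0\to A\to\pi_*L_iE\to\Sigma^{-i}A/(p^\infty,v_1^\infty,\dots,v_i^\infty)\to0.\tag{11}$$
For $i=n$ the last term vanishes. So $E$ and all $E$-modules are $L_n$-local.

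### Proof of Theorem B(3)

Fix $k$, and let $U$ range over the $k$-element subsets of $\{1,\dots,n\}$. The class $\lambda_U=\prod_{j\in U}\lambda_j\in D^k$ defines an $E$-module map $\Sigma^{e(U)}E\to T_k$.

By flatness, $K(h)_*T_k=K(h)_*E\otimes_AD^k$. The action of $A$ on $K(h)_*E$ factors through $S_h$, because $I_h$ is invariant and $v_h$ is invariant modulo $I_h$. Lemma 4.1 therefore shows that
$$\bigvee_{\max U\le n-h}\Sigma^{e(U)}E\longrightarrow T_k\tag{12}$$
is a $K(h)$-equivalence for $0\le h\le n$.

We construct $E$-module maps $T_k=Q_0\to Q_1\to\dots\to Q_{n+1}$ with two properties:

* $Q_j$ is $L_{n-j}$-local.
* For $0\le h\le n-j$, the classes $\lambda_U$ define a $K(h)$-equivalence $\bigvee_{j\le\max U\le n-h}\Sigma^{e(U)}E\to Q_j$.

For $j=0$ this is (12). Suppose $Q_j$ has been constructed, with $j\le n$. Since $Q_j$ is $L_{n-j}$-local, the maps $\lambda_U$ with $\max U=j$ extend to an $E$-module map
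$$\bigvee_{\max U=j}\Sigma^{e(U)}L_{n-j}E\longrightarrow Q_j.\tag{13}$$
Let $Q_{j+1}$ be its cofibre, which is $L_{n-j}$-local.

For $h\le n-j$, the map $E\to L_{n-j}E$ is a $K(h)$-equivalence. So in $K(h)$-homology, (13) is the inclusion of the summands with $\max U=j$. This proves the second property for $Q_{j+1}$. Taking $h=n-j$ shows that $Q_{j+1}$ is $K(n-j)$-acyclic, which proves the first.

In particular $Q_{n+1}=0$. Let $F_j$ be the fibre of $T_k\to Q_{j+1}$. Then $F_j/F_{j-1}$ is the source of (13). ∎

### Proof of Theorem B(4)

Let $0<i<n$. The last term of (11) is nonzero, since it contains a shift of $R_{i+1}$. Each of its elements is killed by a power of $p$ and by a power of $v_1$.

Suppose $\pi_*L_iE$ were torsion-free. It would then embed in its rationalization $A[1/p]$, so the last term of (11) would embed in $A/p^\infty$. This is impossible, because $v_1$ acts injectively on $A/p^\infty$.

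Thus $\pi_*L_iE$ has nonzero torsion, whereas $\pi_*\mathrm{THH}(E)$ has none. This rules out (2) for $n\geq 2$. It also rules out (1), since the cofibre of the unit is a retract of $\mathrm{THH}(E)$ by Theorem A(3). ∎

The same argument applies to the Lubin–Tate theory $E_n$, for which Theorem A and (11) also hold.

**Corollary 5.1.** *For $0<i<n$, no suspension of $L_iE_n$ is a retract of $\mathrm{THH}(E_n)$. In particular, the map $\Sigma^{2p-1}L_1E_2\to\mathrm{THH}(E_2)/E_2$ of [Ag] has no retraction.*

This confirms Agarwal's non-splitting conjecture for that integral cofibre sequence. We make no such claim after $p$-completion.

## 6. Proof of Theorem C

Let $E$ be a standard form of $E(2)$, and put $X=\Sigma^{2p-1}L_1E$. Theorem B(3) gives $T_2\simeq\Sigma^{2p^2+2p-2}L_0E$ and a cofibre sequence
$$X\xrightarrow{\ \lambda_1\ }T_1\longrightarrow\Sigma^{2p^2-1}L_0E.$$
The last term is rational. So $\lambda_1$ induces an equivalence $X^\wedge_p\simeq(T_1)^\wedge_p$, and $X^\wedge_p=\Sigma^{2p-1}L_{K(1)}E$. Completion thus gives an $A$-linear map $c:D^1\to\hat A$ with $c(\lambda_1)=1$. Define $\theta=c(\lambda_2)$.

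**The attaching map.** Rationally, $\lambda_1$ and $\lambda_2$ form a basis of $D^1$. The arithmetic square of $T_1$ therefore gives a fibre sequence
$$T_1\longrightarrow\big(L_0X\vee X_p^\wedge\big)\vee\Sigma^{2p^2-1}L_0E\longrightarrow L_0(X^\wedge_p).$$
On the last summand, the second map is $\theta$. On the first two summands, it is the map from the arithmetic square of $X$, which is its chromatic fracture square. The cofibre of this latter map is $\partial:L_0(X_p^\wedge)\to\Sigma X$. Taking the quotient of source and target by $L_0X\vee X_p^\wedge$ identifies $T_1$ with the fibre of $\partial\theta$.

**The value of $\theta$.** Formula (4) gives
$$dv_1=p\lambda_1,\qquad dv_2=p\lambda_2-(p+1)v_1^p\lambda_1.$$
For $m\ge3$ we have $v_m=0$ and $dv_m=0$ in $D^*$. So (4) becomes
$$p\lambda_m=v_1^{p^{m-1}}\lambda_{m-1}+v_2^{p^{m-2}}\lambda_{m-2}+\alpha_m\,dv_1+\beta_m\,dv_2,\tag{14}$$
with $\alpha_m,\beta_m\in A$ and $\beta_3=v_1v_2^{p-1}$.

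Start from $a_2=0$ and $b_2=1$, and multiply (14) by $p^{m-3}$. Inductively, the first term on the right lies in $A\lambda_1+A\lambda_2$, and the others lie in $A\lambda_1+pA\lambda_2$. Hence $a_m,b_m\in A$, and
$$b_m\equiv v_1^{p^{m-1}}b_{m-1}\pmod p.$$
So each $b_m$ is a unit in $\hat A$.

Applying $c$ to $p^{m-2}\lambda_m=a_m\lambda_1+b_m\lambda_2$ gives
$$\theta\equiv-a_m/b_m\pmod{p^{m-2}}.$$
This proves the limit formula. For $m=3$, equation (14) gives $a_3\equiv v_2^p-v_1^{p+1}v_2^{p-1}$ and $b_3\equiv v_1^{p^2}$ modulo $p$. This proves the congruence for $\theta$.

**Nontriviality.** On homotopy groups, the kernel of $\partial$ is $\hat A+A[1/p]$. If $\partial\theta$ were null, $\theta/p$ would lie in this kernel. Since $A[1/p]\cap\hat A=A$, we would get $\theta\in A+p\hat A$. But the reduction of $\theta$ modulo $p$ contains the term $-v_1^{-p^2}v_2^p$, so it does not lie in $A/p$. Hence $\partial\theta\neq0$. ∎
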